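\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\ME}{\mathcal{ME}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title[Threshold solutions without symmetry or finite variance]{Threshold solutions for the intercritical Hartree equation without symmetry or finite variance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We complete the classification of $H^1$ solutions at the mass-energy threshold for the focusing Hartree equation, in every dimension $d\ge3$ and in the whole intercritical range. The new point is that a threshold solution whose gradient exceeds that of the ground state either blows up in finite time in both directions or is the special solution $Q^+$. Neither symmetry nor finite variance is assumed. Below the threshold we bound the lifespan in terms of the mass and the energy. The proof minimizes a localized variance over a family of bounded weights, which for critical regularity above $1/2$ is built by optimal transport on many scales. The same argument proves the finite time blow-up conjecture of Holmer and Roudenko for all intercritical nonlinear Schr\"odinger equations.
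\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the focusing Hartree equation
\begin{equation}\label{H}
\begin{cases}
iu_t+\Delta u+\big(|x|^{-\gamma}*|u|^2\big)u=0,\quad t\in\R,\ x\in\R^d,\\
u(0)=u_0\in H^1(\R^d),
\end{cases}
\qquad d\ge3,\quad 2<\gamma<\min\{4,d\},
\end{equation}
a mean-field model for bosons with an attractive interaction. It has a unique maximal solution $u\in C((T_-,T_+);H^1)$, and $\|\nabla u(t)\|_{L^2}\to\infty$ at each finite endpoint, see \cite{Caz}. Put
\[
H(u)=\int|\nabla u|^2,\qquad Z(u)=\iint\frac{|u(x)|^2|u(y)|^2}{|x-y|^\gamma}\,dx\,dy .
\]
The flow preserves the mass, the energy and the momentum,
\[
M[u]=\int|u|^2,\qquad E[u]=\tfrac12H(u)-\tfrac14Z(u),\qquad P[u]=\Im\int\bar u\,\nabla u .
\]
The scaling $u\mapsto\lambda^{(d-\gamma+2)/2}u(\lambda x,\lambda^2t)$ makes \eqref{H} critical in $\dot H^s$, where $s=\frac{\gamma-2}2\in(0,1)$.

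The ground state $Q$ is a positive radial solution of
\begin{equation}\label{Q}
-Q+\Delta Q+\big(|x|^{-\gamma}*Q^2\big)Q=0
\end{equation}
which optimizes the Gagliardo--Nirenberg inequality
\begin{equation}\label{GN}
Z(u)\le C_{GN}\,M[u]^{(4-\gamma)/2}H(u)^{\gamma/2},
\end{equation}
see \cite{AR1,MVS}. We compare $u$ with $Q$ through the scale invariant quantities
\[
\ME[u]=\frac{M[u]^{\frac{1-s}s}E[u]}{M[Q]^{\frac{1-s}s}E[Q]},\qquad
\mathcal G[u]^2=\frac{M[u]^{\frac{1-s}s}H(u)}{M[Q]^{\frac{1-s}s}H(Q)} .
\]

When $\ME<1$, Arora \& Roudenko \cite{AR1} proved scattering if $\mathcal G[u_0]<1$. If $\mathcal G[u_0]>1$, they obtained finite time blow-up for radial or finite variance data. For other data they could not exclude \emph{grow-up}, that is, existence on a half-line with unbounded gradient.

The study of the threshold $\ME=1$ began with Duyckaerts \& Merle \cite{DM} and Duyckaerts \& Roudenko \cite{DR} for the nonlinear Schr\"odinger equation (NLS); see also \cite{CFR}. For \eqref{H} with $(d,\gamma)=(5,3)$, Arora \& Roudenko \cite{AR2} classified the radial threshold solutions. Their description involves two special solutions $Q^\pm$, which have the mass and energy of $Q$ and converge exponentially to $e^{it}Q$ as $t\to+\infty$. One has $\mathcal G[Q^-]<1<\mathcal G[Q^+]$, and backward in time $Q^-$ scatters while $Q^+$ blows up. Zhou \cite{Zhou} treated nonradial data and general parameters, assuming that $Q$ is unique and nondegenerate. These two properties were known for $(d,\gamma)=(5,3)$ \cite{AR1,AR2,Chen}, and Fan, Li \& Zhang \cite{FLZ} recently proved them in general; see also \cite{XZZ}. When $\mathcal G[u_0]>1$, however, Zhou's theorem still requires radial symmetry or finite variance.

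The same restriction has a long history for NLS. Holmer \& Roudenko \cite{HR} proved that below the threshold there is either blow-up or grow-up, and conjectured that grow-up does not occur. Gustafson \& Inui \cite{GI} obtained the corresponding alternative at the threshold. Yang \cite{Yang} recently proved the conjecture for the $3$d cubic equation, and Liu \& Yang \cite{LY} extended his result to $d\ge2$ and $0<s\le\frac12$. These two results concern data strictly below the threshold, and their nonlinear estimate fails for $s>\frac12$ \cite[Remark 3.3]{LY}.

Our first result excludes grow-up for all $0<s<1$, up to and including the threshold.

\begin{theorem}\label{thm1}
Let $u$ solve \eqref{H} with $u_0\in H^1(\R^d)$, $\ME[u]\le1$ and $\mathcal G[u_0]>1$.
\begin{enumerate}
\item[a.] If $\ME[u]<1$, then $u$ blows up in finite time in both directions, and
\[
T_+-T_-\le C\,M[u]^{1/s}\big(1-\ME[u]\big)^{-1/2},
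\]
where $C$ depends only on the equation.
\item[b.] If $\ME[u]=1$ and $T_+=+\infty$, then $|x|u_0\in L^2$, $P[u]=0$ and $T_->-\infty$.
\end{enumerate}
\end{theorem}

Thus finite variance is a consequence of existence on a half-line. Together with \cite{Zhou,FLZ}, this gives the full classification.

\begin{theorem}\label{thm2}
Let $u$ solve \eqref{H} with $u_0\in H^1(\R^d)$ and $\ME[u]=1$.
\begin{enumerate}
\item[a.] If $\mathcal G[u_0]>1$, then $T_-$ and $T_+$ are both finite, unless $u=Q^+$ up to symmetries.
\item[b.] If $\mathcal G[u_0]=1$, then $u=e^{it}Q$ up to symmetries.
\item[c.] If $\mathcal G[u_0]<1$, then $u$ is global. It scatters as $t\to\pm\infty$, unless $u=Q^-$ up to symmetries.
\end{enumerate}
\end{theorem}

The symmetries are scaling, phase rotation, translations in space and time, and time reversal. Parts b and c follow from \cite{Zhou,FLZ} and are included for completeness. Part a is new, also for $(d,\gamma)=(5,3)$. Theorem \ref{thm1} uses neither uniqueness nor nondegeneracy of $Q$, and its proof applies to the local equation as well.

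\begin{theorem}\label{thm3}
Let $d\ge1$, $p>1$ and $0<s=\frac d2-\frac2{p-1}<1$. Then Theorem \ref{thm1} holds for $iu_t+\Delta u+|u|^{p-1}u=0$, with $E$ and $Q$ the energy and the ground state of this equation.
\end{theorem}

We do not treat the endpoints $s=0$ and $s=1$, or the generalized Hartree nonlinearities of \cite{AR1,Zhou}.

The proof studies $F(t)=\inf_{\phi\in\mathcal W}\int\phi\,|u(t)|^2$ for a uniformly bounded family of weights $\mathcal W$. Since $F$ is an infimum, $F''$ is bounded above by the virial expression of the minimizing weight. One would like this weight to satisfy $\nabla^2\phi\approx I$ wherever the mass concentrates. For $s\le\frac12$ this is achieved by a periodic version of Yang's projection and averaging construction \cite{Yang,LY}. For $s>\frac12$ the mass may concentrate along a long thin tube, on which no bounded weight can have Hessian close to $I$. But in this range the equation is already mass-supercritical in $d-1$ variables. Our main construction produces a weight whose Hessian has $d-1$ eigenvalues close to $1$ at each point of concentration, in directions which may vary with the point and the scale. A positive definiteness argument converts this into a bound for the nonlocal term. At the threshold the main virial term degenerates, and we control the error by applying \eqref{GN} to a deformation of $u$.

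Section \ref{S2} states the properties of the weights, and Sections \ref{S3} and \ref{S4} construct them. The virial inequality is proved in Section \ref{S5}, and the three theorems in Section \ref{S6}.

\smallskip
\textbf{Notation.} We write $\rho=|u|^2$ and $\rho(B)=\int_B\rho$. The uncentered Hardy--Littlewood maximal operator is $\mathsf M$. Symmetric matrices are ordered as quadratic forms. The sum of the $j$ smallest eigenvalues of $A$ is $\Sigma_j(A)$. It is the minimum of the traces of $A$ on $j$-dimensional subspaces, so $\Sigma_j(A+A')\ge\Sigma_j(A)+\Sigma_j(A')$. Constants $c,C>0$ depend only on $d$ and $s$, unless another dependence is indicated.

\section{Virial weights adapted to the solution}\label{S2}

\subsection{Variational properties of $Q$}
Write $H_Q,Z_Q,E_Q$ for the values of $H,Z,E$ at $Q$. When $M[v]=M[Q]$, inequality \eqref{GN} reads
\begin{equation}\label{D}
D(v):=H(v)-\Theta(Z(v))\ge0,\qquad \Theta(z)=H_Q\,(z/Z_Q)^{2/\gamma}.
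\end{equation}
The Pohozaev identity $4H_Q=\gamma Z_Q$ gives $\Theta'(Z_Q)=\frac12$. We use the following standard consequence of concentration-compactness \cite{Lions} and of the symmetry and decay of ground states \cite{MVS}; see also \cite[Section 2.3]{Zhou}.

\begin{lemma}\label{cc}
Suppose that $M[v_n]=M[Q]$, $H(v_n)\to H_Q$ and $Z(v_n)\to Z_Q$. Then along a subsequence $v_n(\cdot+x_n)\to e^{i\theta_0}\widetilde Q$ in $H^1$, where $x_n\in\R^d$, $\theta_0\in\R$, and $\widetilde Q$ is a positive, radial, exponentially decaying optimizer of \eqref{GN}.
\end{lemma}

After scaling, the data in Theorem \ref{thm1} belong to
\[
\mathcal U=\{u\in H^1:\ M[u]=M[Q],\ E[u]\le E_Q,\ H(u)>H_Q\}.
\]
This set is invariant under the flow. Indeed, if $H(u(t_0))=H_Q$, then $Z(u(t_0))\ge Z_Q$. So $u(t_0)$ optimizes \eqref{GN} and has the same $M,H,Z$ as $Q$. Its Euler--Lagrange equation then shows that $u$ is a standing wave, contrary to $H(u_0)>H_Q$. For $u\in\mathcal U$ we set
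\begin{equation}\label{delta}
\delta(u):=\gamma Z-4H=2(\gamma-2)(H-H_Q)+4\gamma(E_Q-E)>0 .
\end{equation}
In particular $H+Z\le C(1+\delta)$ on $\mathcal U$.

\subsection{The virial identity}
We call a real function $\phi$ a \emph{weight} in two cases: if $\phi$ and all its derivatives are bounded, or if $\phi=\sum_j\psi_j(x_j)$ with periodic $\psi_j\in H^3_{loc}(\R)$. To a weight we associate the field
\[
Y(x)=x-\nabla\phi(x)
\]
and the quantities
\[
H_Y=2\int(\nabla Y\,\nabla u)\cdot\nabla\bar u+\frac12\int\nabla\dv Y\cdot\nabla\rho,
\]
\[
Z_Y=\gamma\iint\frac{(Y(x)-Y(y))\cdot(x-y)}{|x-y|^{\gamma+2}}\rho(x)\rho(y)\,dx\,dy .
\]
For an $H^1$ solution, $t\mapsto\int\phi|u(t)|^2$ is of class $C^2$ and
\begin{equation}\label{virial}
\frac{d^2}{dt^2}\int\phi\,|u|^2=4H-\gamma Z+Z_Y-2H_Y .
\end{equation}
For weights of the first kind this is the usual localized virial identity. For the second kind it follows by mollifying the $\psi_j$. To pass to the limit in the third order term, note that for $\lambda$-periodic $g$ the one-dimensional Sobolev inequality gives $\|g(x_j)u\|_{L^2}\le C_\lambda\|g\|_{L^2(0,\lambda)}\|u\|_{H^1}$.

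\subsection{Adapted weights}
In this subsection and in Sections \ref{S3} and \ref{S4} the equation plays no role. We only assume $d\ge1$ and $0<s<\min\{1,\frac d2\}$. Set
\[
\ell=0\ \text{ if }s\le\tfrac12,\qquad \ell=1\ \text{ if }s>\tfrac12,\qquad\text{so that }\ \ell<2s .
\]
Given $0<\eps<\frac12$, a ball $B$ of radius $r$ is \emph{heavy} if $\rho(B)\ge\eps r^{2s}$, and \emph{light} otherwise.

\begin{proposition}\label{weights}
Let $M>0$ and $0<\eps<\frac12$. There is a constant $C_\eps=C(d,s,M,\eps)$ with the following property. For every $r_*\in(0,1)$ there is a translation invariant family $\mathcal W$ of weights, all bounded by $C_\eps$, such that for each $u\in H^1$ of mass $M$ the infimum
\[
F(u)=\inf_{\phi\in\mathcal W}\int\phi\,|u|^2
\]
is attained at a weight whose field $Y$ satisfies:
\begin{enumerate}
\item[(W1)] $0\le\nabla Y\le2I$ on $\R^d$.
\item[(W2)] $\int|\nabla^2Y|^2\rho\le\eps H(u)$.
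\item[(W3)] If $B=B(x_0,r)$ is heavy and $r\ge r_*$, then $\dv Y\le\ell+\eps$ on $B$. Moreover, there is a symmetric matrix $S\ge0$ with $\tr S\le\ell+\eps$ such that
\[
|Y(x)-Y(x_0)-S(x-x_0)|\le\eps r\quad\text{on }B.
\]
\item[(W4)] If $B$ has radius $1/\eps$ and $\rho(B)\ge\eps$, then $\nabla Y\le\eps I$ on $B$.
\end{enumerate}
\end{proposition}

It is essential that $C_\eps$ does not depend on $r_*$. Fix $s'$ with $s<s'<\min\{1,\frac d2\}$. The H\"older and Sobolev inequalities give
\begin{equation}\label{small}
\rho(B(x,r))\le Cr^{2s'}\|u\|_{H^1}^2 .
\end{equation}
Hence, on a bounded subset of $H^1$, we may choose $r_*$ so small that (W3) covers all heavy balls. When (W1)--(W4) hold in this stronger form, we say that $Y$ is \emph{$\eps$-adapted} to $u$.

The balls in (W3) and (W4) satisfy
\begin{equation}\label{balls}
\rho(B)\ge\eps^2r^{js},\qquad r_*\le r\le\bar r:=\max\{1,M\eps^{-2}\}^{1/s},
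\end{equation}
with $j=2$ and $j=1$, respectively.

\section{Construction of the weights in the case $s\le\frac12$}\label{S3}

The constrained projection, the triangular maximal function and the logarithmic average in this section are due to Yang \cite{Yang}; see also \cite[Section 2]{LY}. We work on a circle, so that the weights themselves are bounded, and we give the details in this setting.

Let $h_1=\eps^2/(8\bar r)$ and $h_0=e^{-N}h_1$, where $N\ge1$ will be chosen in terms of $\eps$. Take $\lambda$ so large that $\bar m:=M/\lambda\le\eps h_0/d$, and let $\T=\R/\lambda\Z$. Fix a coordinate $x_j$. Let $m$ be the $\lambda$-periodization of the marginal of $\rho$ in the variable $x_j$. Then $m$ has mean $\bar m$. The function $f=\sqrt m$ is the norm of an $H^1$ function with values in a Hilbert space, so $\|f'\|_{L^2(\T)}\le\|\partial_ju\|_{L^2}$. Define
\[
A_\sigma(\xi)=2\int_0^1(1-\tau)\,m(\xi+\tau\sigma)\,d\tau,\qquad m^*=\sup_{\sigma\in\R}A_\sigma\ge m .
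\]

\begin{lemma}\label{max}
If $J$ is an interval with endpoint $\xi$, then the mean $m_J$ of $m$ on $J$ is at most $2m^*(\xi)$. Moreover, $m^*\in H^1(\T)$ and $|(m^*)'|\le C\sqrt{m^*}\,\mathsf Mf'$ a.e.
\end{lemma}

\begin{proof}
Let $\xi+\sigma$ be the other endpoint of $J$. Restricting the integral to $\tau\le\frac12$ gives $A_{2\sigma}(\xi)\ge\frac12m_J$. An integration by parts gives $A_\sigma'(\xi)=\frac2\sigma(m_J-m(\xi))$. Since $\sqrt{m_J}$ is a value of $f$ on $J$,
\[
|A_\sigma'(\xi)|\le\frac2{|J|}\big(\sqrt{m_J}+f(\xi)\big)\int_J|f'|\le C\sqrt{m^*(\xi)}\,\mathsf Mf'(\xi).
\]
The right side lies in $L^2(\T)$ and does not depend on $\sigma$. Integrating between two points and taking the supremum in $\sigma$ proves the claim.
\end{proof}

\begin{lemma}\label{proj}
For $h>\bar m$, let $\mathcal C_h$ be the set of $\psi\in W^{2,\infty}(\T)$ with mean zero and $\psi''\le1-\bar m/h$. The functional $\int_\T\big(\psi m+\frac h2|\psi'|^2\big)$ is minimized on $\mathcal C_h$ by a function $\psi_h$ with
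\begin{equation}\label{psih}
\psi_h''=\mathbf 1_{\{m^*>h\}}+\frac mh\,\mathbf 1_{\{m^*\le h\}}-\frac{\bar m}h .
\end{equation}
\end{lemma}

\begin{proof}
Let $g''=h-m$ on $\R$. Then $g$ grows quadratically and $g(\cdot+\lambda)-g$ is affine. Hence the difference $w\ge0$ between $g$ and its convex envelope is periodic. We have $w(\xi)=0$ exactly when the tangent to $g$ at $\xi$ lies below $g$. By Taylor's formula this means $m^*(\xi)\le h$. On this set $w'=0$, and on each complementary interval the envelope is affine. Thus $w\in W^{2,\infty}(\T)$ and $w''=(h-m)\mathbf 1_{\{m^*>h\}}$.

The periodic mean zero solution of $h\psi_h''=m-\bar m+w''$ satisfies \eqref{psih} and belongs to $\mathcal C_h$. If $\psi_h+\zeta\in\mathcal C_h$, then $\zeta''\le0$ on $\{w>0\}$, and so
\[
\int_\T(\zeta m+h\psi_h'\zeta')=-\int_\T\zeta''w\ge0 .
\]
The functional is convex, so $\psi_h$ minimizes it.
\end{proof}

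\begin{proof}[Proof of Proposition \ref{weights} for $s\le\frac12$]
Let $\psi_{j,h}$ be the function of Lemma \ref{proj} for the coordinate $x_j$, and put
\[
\phi_u(x)=\sum_{j=1}^d\frac1N\int_{h_0}^{h_1}\Big(\psi_{j,h}(x_j)+\frac h{2M}\int_\T|\psi_{j,h}'|^2\Big)\frac{dh}h,
\qquad \mathcal W=\{\phi_v:\ v\in H^1,\ M[v]=M\}.
\]
This family is translation invariant. It is uniformly bounded because $|\psi_{j,h}''|\le1$. The sets $\mathcal C_h$ do not depend on $u$, so Lemma \ref{proj} gives $\int\phi_u|u|^2\le\int\phi_v|u|^2$ for every $v$.

By \eqref{psih}, the field of $\phi_u$ has a diagonal gradient with entries $1-a_j(x_j)+e$. Here $e\in[0,\eps/d]$ is a constant, $0\le a_j\le1$, and
\[
Na_j=\log\frac q{h_0}+m\Big(\frac1q-\frac1{h_1}\Big),\qquad q=\min\{h_1,\max\{h_0,m^*\}\}.
\]
This gives (W1). It also shows that $a_j\in H^1(\T)$, so $\phi_u$ is a weight.

On $\{m^*\ge h_1\}$ we have $a_j=1$, hence $a_j'=0$ a.e. Elsewhere $m\le m^*\le q$, and Lemma \ref{max} gives
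\[
N|a_j'|\le\frac{|q'|+|m'|}q\le\frac{C\,\mathsf Mf'}{\sqrt q}.
\]
Therefore $\int_\T|a_j'|^2m\le CN^{-2}\|\partial_ju\|_{L^2}^2$, with $C$ independent of $\lambda$. This is (W2) for large $N$.

Finally, let $B$ satisfy \eqref{balls} and let $x\in B$. Since $2s\le1$, we have $\rho(B)/r\ge\eps^2/\bar r=8h_1$. For each coordinate, the mean of $m$ on one of the intervals $[x_j-2r,x_j]$, $[x_j,x_j+2r]$ is then at least $2h_1$. By Lemma \ref{max}, $m^*(x_j)\ge h_1$. Hence $\nabla Y=eI$ on $B$. This proves (W4), and (W3) with $S=0$.
\end{proof}

\section{Construction of the weights in the case $s>\frac12$}\label{S4}

Here $d\ge2$. We put $b=\frac{1-s}2$. We first construct building blocks at one scale, and then superpose them with small coefficients.

\subsection{Building blocks}
We use two facts from optimal transport. Let $\sigma,\nu$ be probability densities supported in $B(0,L)$, and let $W_2(\sigma,\nu)$ be their quadratic Wasserstein distance. By Brenier's theorem \cite{Bre}, the optimal plan is carried by the graph of $\nabla v$ for a convex function $v$, which may be taken $L$-Lipschitz. By McCann's theorem \cite[Theorem 4.4]{McC}, if $v$ is convex and $\nabla v$ pushes $\sigma$ forward to $\nu$, then
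\begin{equation}\label{MA}
\sigma=\nu(\nabla v)\,\det\nabla^2_{ac}v\qquad\sigma\text{-a.e.},
\end{equation}
where $\nabla^2_{ac}v$ is the absolutely continuous part of the Hessian of $v$.

\begin{lemma}\label{blocks}
For all large $L$ there is a set $\mathcal A_L\subset C_c^\infty(B(0,L/2))$, which contains $0$ and is compact for uniform convergence, with the following properties.
\begin{enumerate}
\item[(i)] Each $a\in\mathcal A_L$ satisfies $|a|\le CL^2$, $|\nabla^ia|\le C_iL$ for $i\ge1$, and $\nabla^2a\ge-CI$.
\item[(ii)] Each nonzero $a\in\mathcal A_L$ satisfies $\int a\,dx\ge cL^{d-2}$.
\item[(iii)] Let $\mu$ be a finite positive measure, and let $a$ minimize $\int a\,d\mu$ over $\mathcal A_L$. If $j\in\{1,2\}$, $|y|\le L/4$ and
\[
\mu(B(y,1))\ge L^{-j(1-b)}\mu(B(y,L))>0,
\]
then $\Sigma_j(\nabla^2a(y))\ge cL^b$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\chi=\chi_0(\cdot/L)$, where $\chi_0\in C_c^\infty(B(0,\frac12))$, $0\le\chi_0\le1$, and $\chi_0=1$ on $B(0,\frac13)$. Let $\eta\in C_c^\infty(B(0,3))$ be an even probability density which is positive on $\overline B(0,2)$. Put $\nu=(\chi*\eta)/\int\chi$, so that $\nu\le CL^{-d}$. For a convex $L$-Lipschitz function $v$ on $\R^d$ with $v(0)=0$, set $v^*(\xi)=\max_{|x|\le L}(x\cdot\xi-v(x))$ and
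\[
a_v=\chi\cdot\Big[\Big(v-\frac{|\cdot|^2}2\Big)*\eta+\int\Big(v^*(\xi)-\frac{|\xi|^2}2\Big)\nu(\xi)\,d\xi+L^{-2}\Big].
\]
Let $\mathcal A_L$ consist of $0$ and all the $a_v$. It is compact by the Arzel\`a--Ascoli theorem. On $B(0,L/2)$ the bracket is $O(L^2)$, its derivatives of each positive order are $O(L)$, and its Hessian is at least $-I$. This gives (i).

Suppose $\int\chi\,d\mu>0$. Let $\sigma=\eta*(\chi\mu)/\int\chi\,d\mu$, and let $\pi$ be the optimal plan from $\sigma$ to $\nu$. Then
\begin{equation}\label{dual}
\frac{\int a_v\,d\mu}{\int\chi\,d\mu}=L^{-2}-\frac12W_2(\sigma,\nu)^2+\int\big(v(x)+v^*(\xi)-x\cdot\xi\big)\,d\pi(x,\xi).
\end{equation}
The last integrand is nonnegative. It vanishes $\pi$-a.e.\ if and only if $\pi$ is carried by the graph of $\nabla v$, and this is the case for some admissible $v$. If $\mu$ is Lebesgue measure on $B(0,L)$, then $\sigma=\nu$, and \eqref{dual} gives (ii).

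Under the hypothesis of (iii) we have $\chi=1$ on $B(y,1)$ and $\operatorname{supp}\chi\subset B(y,L)$. Hence $\sigma\ge cL^{-j(1-b)}$ on $B(y,1)$, and for large $L$
\[
W_2(\sigma,\nu)^2\ge\sigma(B(y,1))-\nu(B(y,2))\ge cL^{-2+2b}-CL^{-d}>2L^{-2}.
\]
So the minimum of $\int a\,d\mu$ is negative. By \eqref{dual}, every minimizer is of the form $a_v$ with $\nabla v$ pushing $\sigma$ forward to $\nu$. By \eqref{MA}, $\det\nabla^2_{ac}v\ge cL^{d-j(1-b)}$ a.e.\ on $B(y,1)$.

The matrix $A=\nabla^2(v*\eta)(y)$ satisfies $A\ge c\int_{B(y,1)}\nabla^2_{ac}v$. Since $\det^{1/d}$ is concave and monotone on nonnegative matrices, $\det A\ge cL^{d-j(1-b)}$. Also $0\le A\le CL\,I$. Therefore the product of the $j$ smallest eigenvalues of $A$ is at least $cL^{jb}$, and their sum is at least $cL^b$. As $\nabla^2a_v(y)=A-I$, this proves (iii).
\end{proof}

\subsection{The family of weights}
Let $k_0$ be a large integer and $R$ a large number. Set $r_{k_0}=R$ and, for $k>k_0$,
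\[
\theta=\frac1{6d+28},\qquad L_k=k^\theta,\qquad \kappa_k=k^{-1}L_k^{-b/2},\qquad r_k=\frac{r_{k-1}}{L_k}.
\]
The parameters are chosen in the following order: first $k_0$, depending on $\eps$; then $R$, depending on $k_0,\eps,M$; and finally $n>k_0$ with $r_n<r_*$. If $k_0$ is large, then $\sum_{k>k_0}\kappa_k$ and $\sup_{k>k_0}\kappa_kL_k^5$ are as small as we wish. Moreover, $\kappa_kL_kr_k$ decreases, and $\kappa_kL_k/r_k$ increases, by a factor of at least $2$ at each step.

Consider all functions of the form
\begin{equation}\label{Phi}
\Phi=\sum_{k_0<k\le n}\Phi_k,\qquad \Phi_k(y)=\kappa_kr_k^2\sum_{z\in\Gamma_k}a_{k,z}\Big(\frac{y-z}{r_k}\Big),
\end{equation}
where $\Gamma_k$ is any translate of the lattice $\frac{r_{k-1}}{2\sqrt d}\Z^d$ and $a_{k,z}\in\mathcal A_{L_k}$. Every point is within $r_{k-1}/4$ of $\Gamma_k$, and the balls $B(z,r_{k-1}/2)$, $z\in\Gamma_k$, have bounded overlap. By Lemma \ref{blocks}(i),
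\begin{equation}\label{layer}
|\Phi_k|\le C\kappa_kR^2,\qquad |\nabla^i\Phi_k|\le C_i\kappa_kL_kr_k^{2-i}\ \ (i\ge1),\qquad \nabla^2\Phi_k\ge-C\kappa_kI .
\end{equation}
We may therefore assume that $|\Phi|\le R^2$, and that every partial sum of the $\nabla^2\Phi_k$ is at least $-\frac\eps4I$.

Let $\mathcal W$ be the set of Moreau envelopes
\[
\phi(x)=\min_y\Big(\Phi(y)+\frac{|x-y|^2}2\Big)
\]
of the functions \eqref{Phi}. (A related use of such envelopes occurs in weak optimal transport \cite{GJ}.) The map $\Psi=\mathrm{id}+\nabla\Phi$ is a diffeomorphism of $\R^d$. The minimum is attained at $y=\Psi^{-1}(x)$, and $\nabla\phi(x)=x-\Psi^{-1}(x)$. Hence $\phi$ is a smooth weight with $|\phi|\le R^2$, and its field satisfies
\begin{equation}\label{Y}
Y=\Psi^{-1},\qquad\nabla Y=(I+\nabla^2\Phi)^{-1}\circ Y,\qquad|\nabla^2Y|\le C\,|\nabla^3\Phi|\circ Y .
\end{equation}
Thus (W1) holds, $\mathcal W$ is translation invariant, and we can take $C_\eps=R^2$.

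\subsection{Proof of Proposition \ref{weights} for $s>\frac12$}\

\textbf{Step 1:} \emph{Each block is a minimizer.}
By a diagonal argument, any sequence of functions \eqref{Phi} has a subsequence which converges locally uniformly to a function of the same form. The envelopes then converge pointwise and boundedly. So the infimum $F(u)$ is attained. Fix a minimizing $\Phi$, and let $\mu$ be the image of $\rho\,dx$ under $Y$.

If $\widetilde\Phi$ is another function of the form \eqref{Phi}, then testing its envelope with $y=Y(x)$ gives $\widetilde\phi\le\phi+(\widetilde\Phi-\Phi)\circ Y$. Hence $\int(\widetilde\Phi-\Phi)\,d\mu\ge0$. Changing one block at a time, we find that
\begin{equation}\label{EL}
a_{k,z}\ \text{ minimizes }\ a\mapsto\int a\Big(\frac{y-z}{r_k}\Big)d\mu(y)\ \text{ over }\mathcal A_{L_k}.
\end{equation}

\textbf{Step 2:} \emph{Nonzero blocks cost kinetic energy.}
Let $\Omega_k$ be the union of the balls $B(z,r_{k-1}/2)$ with $a_{k,z}\ne0$. We claim that
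\begin{equation}\label{hardy}
\mu(\Omega_k)\le CL_k^{3d+12}r_k^2\,H(u).
\end{equation}
Write $L,r,\kappa$ for $L_k,r_k,\kappa_k$. Suppose $a_{k,z}\neq0$, and let $A(y)=a_{k,z}((y-z)/r)$ and $g=A\circ Y$. Since $0\in\mathcal A_L$, \eqref{EL} gives $\int g\rho\le0$. We show that $\int g\,dx$ is positive, which forces $\rho$ to be far from constant.

Let $\Psi_-=\mathrm{id}+\sum_{i<k}\nabla\Phi_i$ and $Y_-=\Psi_-^{-1}$. By \eqref{layer},
\begin{equation}\label{coarse}
\tfrac12I\le\nabla\Psi_-\le LI,\qquad|\nabla^2\Psi_-|\le C\kappa/r,\qquad|\Psi-\Psi_-|\le C\kappa Lr .
\end{equation}
As $Y_-$ is $2$-Lipschitz, also $|Y-Y_-|\le C\kappa Lr\le Lr/2$. The Jacobian $J=\det\nabla\Psi_-$ satisfies $|\nabla\log J|\le C\kappa/r$. So $J=J(z)(1+O(\kappa L))$ on $B(z,Lr)$, and $J(z)\ge2^{-d}$. By Lemma \ref{blocks}(i) and (ii),
\[
\int A\circ Y_-\,dx=\int AJ\,dy\ge J(z)\,r^d\big(cL^{d-2}-C\kappa L^{d+3}\big).
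\]
The difference $g-A\circ Y_-$ is bounded by $C\kappa L^2$. It vanishes outside $\Psi_-(B(z,Lr))$, a set of measure at most $CJ(z)(Lr)^d$. Since $\kappa L^5$ is small, we obtain $\int g\,dx\ge cr^dL^{d-2}$.

By \eqref{coarse}, the set $Y^{-1}(B(z,Lr/2))$ is contained in $B_z:=B(\Psi(z),L^2r)$. Thus $g$ vanishes outside $B_z$, $|g|\le CL^2$, and $\int g\,dx\ge cL^{-d-2}|B_z|$. Let $f=|u|$, let $\bar f$ be its mean on $B_z$, and let $\|\cdot\|$ be the norm of $L^2(B_z)$. Then
\[
\bar f^{\,2}\int g\le\int g\,(\bar f^{\,2}-f^2)\le CL^2\|f-\bar f\|\,\|f\| .
\]
Consequently $\|f\|^2=\bar f^{\,2}|B_z|+\|f-\bar f\|^2\le CL^{d+4}\|f-\bar f\|\,\|f\|$. The Poincar\'e inequality on $B_z$ now gives
\[
\mu(B(z,Lr/2))\le\|f\|^2\le CL^{2d+12}r^2\int_{B_z}|\nabla u|^2 .
\]
The points $\Psi(z)$, $z\in\Gamma_k$, are $cLr$-separated because $Y$ is $2$-Lipschitz. So the balls $B_z$ overlap at most $CL^d$ times, and \eqref{hardy} follows.

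\textbf{Step 3:} \emph{Proof of \textup{(W2)}.}
By \eqref{layer}, $|\nabla^3\Phi|\le C\sum_k\kappa_kL_kr_k^{-1}\mathbf 1_{\Omega_k}$. The coefficients at least double at each step, so the sum is at most twice its largest term. By \eqref{Y} and \eqref{hardy},
\[
\int|\nabla^2Y|^2\rho\le C\sum_k\frac{\kappa_k^2L_k^2}{r_k^2}\,\mu(\Omega_k)\le CH(u)\sum_{k>k_0}k^{-2}L_k^{3d+14}=CH(u)\sum_{k>k_0}k^{-3/2}.
\]
This is at most $\eps H(u)$ if $k_0$ is large.

\textbf{Step 4:} \emph{Concentration produces large eigenvalues.}
Let $B=B(x_0,r)$ satisfy \eqref{balls} with $j\in\{1,2\}$. We take $R\ge4\bar r$ and define $m$ by $r_{m+1}<4r\le r_m$. Then $m<n$. Since $r\le\bar r$, we have $m\to\infty$ as $R\to\infty$, uniformly in $B$ and $r_*$.

Let $y\in Y(B)$. By (W1), $Y(B)\subset B(y,r_m)$. Since $\eps^2(R/4)^{js}\ge M$,
\begin{equation}\label{lower}
\mu(B(y,r_m))\ge\eps^2\Big(\frac{r_m}{4L_{m+1}}\Big)^{js}\ge M\,L_{m+1}^{-2}\Big(\frac{r_m}R\Big)^{js}.
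\end{equation}
Let $\mathcal K$ be the set of $k\in(k_0,m]$ for which
\[
\mu(B(y,r_k))\ge L_k^{-j(1-b)}\mu(B(y,r_{k-1})).
\]
Multiplying the ratios of the masses of consecutive balls, we get
\[
\mu(B(y,r_m))\le M\prod_{k_0<k\le m,\ k\notin\mathcal K}L_k^{-j(1-b)}\le M\Big(\frac{r_m}R\Big)^{j(1-b)}L_{m+1}^{2\#\mathcal K}.
\]
As $1-b-s=b$, comparison with \eqref{lower} yields $L_{m+1}^{2\#\mathcal K+2}\ge\prod_{k_0<k\le m}L_k^b$. For large $m$, at least $m/2$ of these indices satisfy $L_k\ge L_{m+1}^{1/2}$. Hence $\#\mathcal K\ge cm$.

For each $k\in\mathcal K$ choose $z\in\Gamma_k$ with $|y-z|\le r_{k-1}/4$. By \eqref{EL} and Lemma \ref{blocks}(iii), applied to the rescaled measure, this block contributes at least
\[
c\,\kappa_kL_k^b=c\,k^{-1+\theta b/2}\ge c\,m^{-1+\theta b/2}
\]
to $\Sigma_j$ of the Hessian at $y$. All remaining blocks together contribute at least $-C\sum\kappa_k\ge-1$. By superadditivity,
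\[
\Sigma_j\Big(\sum_{k\le m'}\nabla^2\Phi_k(y)\Big)\ge c\,m^{\theta b/2}-1\qquad\text{for }m\le m'\le n .
\]
Thus all but at most $j-1$ eigenvalues of this matrix tend to infinity with $R$, and the others are at least $-\eps/4$. For large $R$ we conclude that
\begin{equation}\label{trace}
\tr\Big(I+\sum_{k\le m'}\nabla^2\Phi_k(y)\Big)^{-1}\le j-1+\eps\qquad\text{for }y\in Y(B),\ m\le m'\le n .
\end{equation}
With $m'=n$, this and \eqref{Y} give (W4) and the first assertion of (W3).

\textbf{Step 5:} \emph{Affine approximation.}
Let $B$ be as in (W3), and put
\[
y_0=Y(x_0),\qquad S=\Big(I+\sum_{k\le m}\nabla^2\Phi_k(y_0)\Big)^{-1}.
\]
Then $S\ge0$, and $\tr S\le1+\eps$ by \eqref{trace}. For $x\in B$ and $y=Y(x)$ we have $|y-y_0|\le2r$ and $x-x_0=\Psi(y)-\Psi(y_0)$. We use Taylor's formula for $k\le m$ and the bound on $\nabla\Phi_k$ for $k>m$. Since $r_{m+1}<4r\le r_m$,
\[
|x-x_0-S^{-1}(y-y_0)|\le Cr^2\sum_{k\le m}\frac{\kappa_kL_k}{r_k}+C\sum_{k>m}\kappa_kL_kr_k\le C\kappa_mL_m\,r\le\frac{\eps r}2 .
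\]
Applying $S$ gives the second assertion of (W3). Proposition \ref{weights} is proved. \qed

\section{The virial inequality}\label{S5}

We return to \eqref{H}. For an adapted weight, the error in \eqref{virial} is dominated by the main term, uniformly on $\mathcal U$.

\begin{proposition}\label{vir}
There are $c_0,\eps_0>0$ such that, if $u\in\mathcal U$, $\eps\le\eps_0$ and $Y$ is $\eps$-adapted to $u$, then
\[
-\delta(u)+Z_Y-2H_Y\le-c_0\,\delta(u).
\]
\end{proposition}

In this section $o(1)$ denotes a quantity which tends to $0$ with $\eps$, uniformly over the $u$ and $Y$ under consideration.

\subsection{The potential term}
Set
\[
\gamma_0=\ell<\gamma-2,\qquad \widetilde Z_Y=\iint\frac{|Y(x)-Y(y)|}{|x-y|^{\gamma+1}}\rho(x)\rho(y)\,dx\,dy ,
\]
so that $|Z_Y|\le C\widetilde Z_Y$.

\begin{lemma}\label{pot}
Let $Y$ be $\eps$-adapted to $u$. Then:
\begin{enumerate}
\item[(i)] $Z_Y\le\gamma_0Z+o(1)(H+Z)$.
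\item[(ii)] $\widetilde Z_Y=o(1)$ if $u$ ranges over a fixed bounded subset of $H^1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We decompose the kernel over balls, in the spirit of Fefferman \& de la Llave \cite{FL}. Write $w=x-y$ and $G_t(w)=e^{-|w|^2/(2t^2)}$. For $\beta>0$ we have $\int_0^\infty G_t(w)t^{-\beta-1}dt=c_\beta|w|^{-\beta}$, and $c_{\gamma+2}=\gamma c_\gamma$. Fix $K\ge1$. For $B=B(z,Kt)$ put
\[
\mathcal I(B)=\iint_{B\times B}G_t(w)\rho(x)\rho(y),\qquad
\mathcal J(B)=\iint_{B\times B}\frac{(Y(x)-Y(y))\cdot w}{t^2}G_t(w)\rho(x)\rho(y),
\]
and let $d\omega=(c_\gamma|B|t^{\gamma+1})^{-1}dz\,dt$. The set of $z$ for which $x,y\in B$ has measure between $(1-C|w|/(Kt))|B|$ and $|B|$. Since $Y$ is $2$-Lipschitz, it follows that
\begin{equation}\label{dec}
\int\mathcal I\,d\omega\le Z,\qquad Z_Y\le\int\mathcal J\,d\omega+\frac CKZ .
\end{equation}

\emph{Heavy balls.} Let $S$ be given by (W3). On $B\times B$,
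\[
(Y(x)-Y(y))\cdot w\le Sw\cdot w+4\eps K^2t^2 .
\]
The kernel $(\tr S-t^{-2}Sw\cdot w)G_t(w)$ has Fourier transform $t^2(S\xi\cdot\xi)\widehat G_t(\xi)\ge0$. Its quadratic form at $\rho\mathbf 1_B$ is therefore nonnegative, and
\begin{equation}\label{heavy}
\mathcal J(B)\le(\ell+\eps+4\eps K^2)\,\mathcal I(B).
\end{equation}

\emph{Light balls.} Here we use only $\mathcal J(B)\le C\rho(B)^2$. Let $f_r(z)\ge0$ be the square root of the mean of $\rho$ on $B(z,r)$. The light balls contribute at most
\begin{equation}\label{light}
CK^\gamma\iint_{B(z,r)\text{ light}}f_r(z)^4\,r^{d-\gamma}\,dz\,\frac{dr}r .
\end{equation}
By Fubini's theorem, the same integral over all balls is a constant multiple of $Z$. Fix $A\ge2$. Rescaling $r$, we see that the region $f_r\le2f_{Ar}$ contributes at most $CA^{\gamma-d}Z$ to the integral in \eqref{light}.

Let $q=\frac{2d}{d+2}\in(1,2)$ and $g=(\mathsf M|\nabla u|^q)^{1/q}$, so that $\int g^2\le CH$. The Sobolev--Poincar\'e inequality on $B(z,Ar)$ gives $f_r\le f_{Ar}+C_Arg$. In the remaining region we thus have $f_r\le2C_Arg$, and also $f_r^2\le C\eps r^{\gamma-2-d}$ because the ball is light. With $\beta=d-\gamma+4$, this region contributes at most
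\[
C_A\iint\min\{g(z)^4r^\beta,\ \eps^2r^{-\beta}\}\,\frac{dr}r\,dz\le C_A\eps\int g^2\le C_A\eps H .
\]
Together with \eqref{dec} and \eqref{heavy}, this yields
\[
Z_Y\le\Big(\ell+\eps+4\eps K^2+\frac CK+CK^\gamma A^{\gamma-d}\Big)Z+C_AK^\gamma\eps H .
\]
We choose $K$ large, then $A$ large, and then $\eps$ small.

(ii) Fix $\gamma'$ with $\gamma<\gamma'<\min\{4,d\}$, and let $t=\eps^{1/(2\gamma)}$. The pairs with $|w|\ge1/\eps$ contribute at most $2\eps^\gamma M[u]^2$. By \eqref{GN} with exponent $\gamma'$, those with $|w|\le t$ contribute at most $Ct^{\gamma'-\gamma}\|u\|_{H^1}^4$. Among the other pairs, those with $\rho(B(x,1/\eps))\ge\eps$ contribute at most $\eps Z$, by (W4). The rest contribute at most $2t^{-\gamma}\eps M[u]=2\sqrt\eps\,M[u]$.
\end{proof}

\subsection{Proof of Proposition \ref{vir}}
Put $X=Z_Y-2H_Y$ and $H^0_Y=\int(\nabla Y\,\nabla u)\cdot\nabla\bar u$. By (W1) and (W2),
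\begin{equation}\label{X}
H_Y^0\ge0,\qquad X\le Z_Y-4H^0_Y+C\sqrt\eps\,H .
\end{equation}

\textbf{Case 1:} \emph{$\delta$ is large.}
We have $4H\le8E_Q+2Z$ and $Z\ge\delta/\gamma$. By \eqref{X} and Lemma \ref{pot}(i),
\[
-\delta+X\le4H-(\gamma-\gamma_0)Z+o(1)(H+Z)\le8E_Q-\frac{\gamma-2-\gamma_0}\gamma\,\delta+o(1)(1+\delta).
\]
This proves the claim for $\delta\ge\delta_1$ and small $\eps$, where $\delta_1$ is a constant independent of $\eps$.

\textbf{Case 2:} \emph{$\delta$ is small.}
We use a variant of Banica's argument \cite{Ban}, also employed in \cite{DR,AR2}, in which a change of variables replaces the change of phase. Let $\delta\le1$, so that $u$ lies in a fixed bounded subset of $H^1$. We may assume $X>0$. Then \eqref{X} and Lemma \ref{pot}(ii) give
\begin{equation}\label{o1}
H_Y^0+\widetilde Z_Y=o(1).
\end{equation}
By \eqref{delta}, $Z-Z_Q=2(H-H_Q)+4(E_Q-E)$ lies in $[0,C\delta]$. Since $\Theta'(Z_Q)=\frac12$, there is a constant $C_1\ge1$ such that
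\begin{equation}\label{deficit}
D(u)=-2(E_Q-E)+O(\delta^2)\le C_1\delta^2,\qquad\Theta'(Z)=\tfrac12+O(\delta).
\end{equation}

For $|\tau|\le\frac14$ the map $x\mapsto x+\tau Y(x)$ is a bi-Lipschitz diffeomorphism, with Jacobian $J_\tau=\det(I+\tau\nabla Y)$. Define $u_\tau$ by
\[
u_\tau(x+\tau Y(x))=J_\tau(x)^{-1/2}u(x).
\]
Then $M[u_\tau]=M[Q]$. By (W2), $u_\tau\in H^1$, and
\[
H(u_\tau)=\int\big|(I+\tau\nabla Y)^{-1}\big(\nabla u-\tfrac12u\nabla\log J_\tau\big)\big|^2 .
\]
We have $\nabla\log J_\tau=\tau\nabla\dv Y+O(\tau^2|\nabla^2Y|)$, and (W1) gives
\[
(I+\tau\nabla Y)^{-2}\le I-2\tau\nabla Y+C\tau^2\nabla Y .
\]
Expanding the square and using (W2), we get
\[
H(u_\tau)\le H-\tau H_Y+C\tau^2\big(H_Y^0+\sqrt\eps\,H\big).
\]
Similarly,
\begin{equation}\label{Ztau}
Z(u_\tau)=Z-\tau Z_Y+O(\tau^2\widetilde Z_Y),
\end{equation}
because $Z(u_\tau)=\iint|x-y+\tau(Y(x)-Y(y))|^{-\gamma}\rho(x)\rho(y)$. We insert these expansions into \eqref{D} and use \eqref{o1} and \eqref{deficit}. This gives
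\[
0\le D(u_\tau)\le C_1\delta^2+\frac\tau2X+o(1)\big(|\tau|\delta+\tau^2\big).
\]
If $\delta\le\delta_0:=1/(32C_1)$, we may take $\tau=-8C_1\delta$. We obtain $X\le(\frac14+o(1))\delta\le\delta/2$ for small $\eps$.

\textbf{Case 3:} \emph{$\delta_0\le\delta\le\delta_1$.}
Again $u$ lies in a fixed bounded subset of $H^1$. By \eqref{X} and Lemma \ref{pot}(ii), $X\le o(1)\le\delta/2$ for small $\eps$. \qed

\section{Blow-up and classification}\label{S6}

\subsection{Proof of Theorem \ref{thm1}}
By scaling we assume $M[u]=M[Q]=:M$. Then $u(t)\in\mathcal U$ for all $t$, and $\delta(t):=\delta(u(t))$ is positive and continuous.

\textbf{Step 1:} \emph{Concavity.}
Let $\eps\le\eps_0$, and let $[t_1,t_2]\subset(T_-,T_+)$. By \eqref{small} we can choose $r_*$ smaller than the radius of every ball which is heavy for some $u(t)$, $t\in[t_1,t_2]$. Take $\mathcal W$ from Proposition \ref{weights} and put $F(t)=F(u(t))$. This function is continuous, and $|F|\le C_\eps M$.

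Fix $t_0\in(t_1,t_2)$, and let $\phi$ be the adapted minimizer for $u(t_0)$. Then $F(t)\le\int\phi|u(t)|^2$, with equality at $t=t_0$. By \eqref{virial} and Proposition \ref{vir},
\[
\limsup_{h\to0}\frac{F(t_0+h)+F(t_0-h)-2F(t_0)}{h^2}\le-c_0\delta(t_0).
\]
A continuous function with nonpositive upper second symmetric derivative is concave. Hence $F+c_0V$ is concave on $[t_1,t_2]$, where $V''=\delta$. In particular $F$ is concave. We take $\eps=\eps_0$ and compare the values at the endpoints and at the midpoint. This gives
\begin{equation}\label{key}
\int_{t_1}^{t_2}\min\{t-t_1,\ t_2-t\}\,\delta(t)\,dt\le\frac{4C_{\eps_0}M}{c_0}.
\end{equation}
The right side does not depend on $u$, $t_1$ or $t_2$.

\textbf{Step 2:} \emph{Below the threshold.}
By \eqref{delta}, $\delta(t)\ge4\gamma E_Q(1-\ME[u])$. So \eqref{key} gives $T_+-T_-\le C(1-\ME[u])^{-1/2}$. Undoing the scaling multiplies the lifespan by $(M[u]/M[Q])^{1/s}$. This proves part a.

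\textbf{Step 3:} \emph{At the threshold.}
Let $E[u]=E_Q$ and $T_+=+\infty$. If $T_-=-\infty$, the left side of \eqref{key} on $[-T,T]$ tends to infinity with $T$. Hence $T_-$ is finite.

Applying \eqref{key} on $[0,T]$ with $T\to\infty$, we find $t_n\ge0$ with $\delta(t_n)\to0$. Then $H(u(t_n))\to H_Q$ and $Z(u(t_n))\to Z_Q$. By Lemma \ref{cc} we may assume that $u(\cdot+x_n,t_n)\to e^{i\theta_0}\widetilde Q$ in $H^1$. Conservation of momentum gives $P[u]=0$.

To obtain finite variance we compare $u_0$ with $\widetilde Q$, as Duyckaerts \& Roudenko \cite{DR} did for radial data with a fixed cutoff. Let $\eps\le\eps_0$ be so small that $B=B(0,1/\eps)$ satisfies $\int_B|u_0|^2\ge\eps$. Choose $n$, and then $T>t_n$, such that
\[
C_\eps\big\||u(\cdot+x_n,t_n)|^2-\widetilde Q^2\big\|_{L^1}\le1,\qquad 2C_\eps M\,t_n/T\le1 .
\]
Now apply Step 1 on $[0,T]$. This order of choices is possible because $C_\eps$ does not depend on $r_*$. Concavity gives $F(0)\le F(t_n)+1$.

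Let $\phi$ be the adapted minimizer for $u_0$. All its translates belong to $\mathcal W$. So for every $z\in\R^d$,
\[
\int\phi\,|u_0|^2\le F(t_n)+1\le\int\phi(z+x)\,\widetilde Q(x)^2\,dx+2\le M\phi(z)+\frac12\int|x|^2\widetilde Q^2+2 .
\]
In the last step we used that $\nabla^2\phi\le I$ and that $\widetilde Q$ is radial. Taking the infimum over $z$, we get
\[
\int(\phi-\inf\phi)\,|u_0|^2\le C_2:=\frac12\int|x|^2\widetilde Q^2+2 .
\]
By (W4), $\nabla^2\phi\ge\frac12I$ on $B$. Thus for $x,y\in B$,
\[
\tfrac18|x-y|^2\le\phi(x)+\phi(y)-2\phi\big(\tfrac{x+y}2\big)\le\phi(x)+\phi(y)-2\inf\phi .
\]
It follows that $\iint_{B\times B}|x-y|^2|u_0(x)|^2|u_0(y)|^2\le16MC_2$. The bound does not depend on $\eps$. Letting $\eps\to0$, we find that $\int|x-y|^2|u_0(x)|^2dx<\infty$ for some $y$. Hence $|x|u_0\in L^2$, and part b is proved. \qed

\subsection{Proof of Theorem \ref{thm2}}
We use three known results.
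\begin{enumerate}
\item[(1)] By \cite[Theorems 1.2 and 1.3]{FLZ}, with $p=2$ and $\alpha=d-\gamma$, the positive $H^1$ solution of \eqref{Q} is unique up to translations, and the kernel of
\[
L_+h=-\Delta h+h-(|x|^{-\gamma}*Q^2)h-2(|x|^{-\gamma}*(Qh))Q
\]
is spanned by $\partial_1Q,\dots,\partial_dQ$. In particular, the optimizer of \eqref{GN} is unique up to symmetries. For $(d,\gamma)=(5,3)$ one may use \cite{AR1,AR2,Chen} instead.
\item[(2)] By \cite[Theorems 1.5 and 1.6]{Zhou}, the properties in (1) imply that $Q^\pm$ exist. They also imply that, for solutions with $\ME=1$ and $P=0$, statements b and c of Theorem \ref{thm2} hold, and statement a holds if $|x|u_0\in L^2$.
\item[(3)] By \cite{AR1}, solutions with $P=0$, $\ME<1$ and $\mathcal G[u_0]<1$ are global and scatter in both directions.
\end{enumerate}

Suppose that $\mathcal G[u_0]>1$ and that $T_+$ or $T_-$ is infinite. After a time reversal, $T_+=+\infty$. Theorem \ref{thm1}b gives $P[u]=0$ and $|x|u_0\in L^2$. By (2), $u=Q^+$ up to symmetries. This proves part a.

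For parts b and c, it remains to consider $P[u]\ne0$. The Galilean transformation to zero momentum preserves $M$ and $Z$ and strictly lowers $H$. If $\mathcal G[u_0]=1$, then $u_0$ optimizes \eqref{GN}, so this is impossible. If $\mathcal G[u_0]<1$, the transformed solution is global and scatters by (3), and so does $u$. \qed

\subsection{Proof of Theorem \ref{thm3}}
For NLS we put
\[
Z(u)=\frac4{p+1}\int|u|^{p+1},\qquad\gamma=\frac{d(p-1)}2,\qquad\gamma_0=\frac{\ell(p-1)}2,
\]
\[
Z_Y=\frac{2(p-1)}{p+1}\int\dv Y\,|u|^{p+1},\qquad\widetilde Z_Y=\int|\nabla Y|\,|u|^{p+1}.
\]
Then $E=\frac12H-\frac14Z$ and $\gamma_0<s(p-1)=\gamma-2$. With this notation \eqref{D}, Lemma \ref{cc}, \eqref{delta} and \eqref{virial} are the classical facts for NLS, see \cite{Wei,Lions,Caz}. Proposition \ref{weights} applies because $s<d/2$. The expansion \eqref{Ztau} follows from $Z(u_\tau)=\frac4{p+1}\int J_\tau^{-(p-1)/2}|u|^{p+1}$. So the proofs of Proposition \ref{vir} and Theorem \ref{thm1} apply without change once Lemma \ref{pot} is verified.

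We use Hedberg's argument \cite{Hed}. Suppose that $\rho(B(x,r))\le\kappa r^{2s}$ for all $r>0$. For almost every such $x$ and all $r>0$, comparison of $u(x)$ with its mean on $B(x,r)$ gives
\[
|u(x)|\le Cr\,\mathsf M|\nabla u|(x)+C\kappa^{1/2}r^{-2/(p-1)}.
\]
Optimizing in $r$, we obtain
\begin{equation}\label{hed}
|u(x)|^{p+1}\le C\kappa^{(p-1)/2}\big(\mathsf M|\nabla u|(x)\big)^2 .
\end{equation}
On the union of the heavy balls, $\dv Y\le\ell+\eps$ by (W3). Outside this union, \eqref{hed} holds with $\kappa=\eps$. This proves Lemma \ref{pot}(i).

For (ii), let $\|u\|_{H^1}\le\Lambda$. If $\rho(B(x,1/\eps))\ge\eps$, then $|\nabla Y(x)|\le C\eps$ by (W4). Otherwise, \eqref{small} gives
\[
\rho(B(x,r))\le\min\{\eps,\ C\Lambda^2r^{2s'}\}\le C_\Lambda\,\eps^{1-s/s'}r^{2s}\qquad\text{for }r\le1/\eps,
\]
while $\rho(B(x,r))\le\Lambda^2\eps^{2s}r^{2s}$ for $r\ge1/\eps$. At these points \eqref{hed} holds with $\kappa=o(1)$. Hence $\widetilde Z_Y=o(1)$. \qed

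\begin{thebibliography}{99}
\bibitem{AR1} A. K. Arora and S. Roudenko, \emph{Global behavior of solutions to the focusing generalized Hartree equation}, Michigan Math. J. 71 (2022); arXiv:1904.05339.
\bibitem{AR2} A. K. Arora and S. Roudenko, \emph{Threshold solutions for the Hartree equation}, arXiv:2210.07344.
\bibitem{Ban} V. Banica, \emph{Remarks on the blow-up for the Schr\"odinger equation with critical mass on a plane domain}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 3 (2004).
\bibitem{Bre} Y. Brenier, \emph{Polar factorization and monotone rearrangement of vector-valued functions}, Comm. Pure Appl. Math. 44 (1991).
\bibitem{CFR} L. Campos, L. G. Farah and S. Roudenko, \emph{Threshold solutions for the nonlinear Schr\"odinger equation}, Rev. Mat. Iberoam. 38 (2022).
\bibitem{Caz} T. Cazenave, \emph{Semilinear Schr\"odinger equations}, Courant Lecture Notes 10, Amer. Math. Soc., 2003.
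\bibitem{Chen} G. Chen, \emph{Nondegeneracy of ground states and multiple semiclassical solutions of the Hartree equation for general dimensions}, Results Math. 76 (2021).
\bibitem{DM} T. Duyckaerts and F. Merle, \emph{Dynamic of threshold solutions for energy-critical NLS}, Geom. Funct. Anal. 18 (2009).
\bibitem{DR} T. Duyckaerts and S. Roudenko, \emph{Threshold solutions for the focusing 3D cubic Schr\"odinger equation}, Rev. Mat. Iberoam. 26 (2010).
\bibitem{FLZ} S. Fan, G.-D. Li and J. Zhang, \emph{Symmetry, uniqueness and nondegeneracy of positive solutions of the Choquard equation}, arXiv:2611.02980.
\bibitem{FL} C. Fefferman and R. de la Llave, \emph{Relativistic stability of matter I}, Rev. Mat. Iberoam. 2 (1986).
\bibitem{GJ} N. Gozlan and N. Juillet, \emph{On a mixture of Brenier and Strassen theorems}, Proc. Lond. Math. Soc. 120 (2020).
\bibitem{GI} S. Gustafson and T. Inui, \emph{Blow-up or grow-up for the threshold solutions to the nonlinear Schr\"odinger equation}, Dyn. Partial Differ. Equ. 20 (2023).
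\bibitem{Hed} L. I. Hedberg, \emph{On certain convolution inequalities}, Proc. Amer. Math. Soc. 36 (1972).
\bibitem{HR} J. Holmer and S. Roudenko, \emph{Divergence of infinite-variance nonradial solutions to the 3D NLS equation}, Comm. Partial Differential Equations 35 (2010).
\bibitem{Lions} P.-L. Lions, \emph{The concentration-compactness principle in the calculus of variations. The locally compact case, parts 1 and 2}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 1 (1984).
\bibitem{LY} B. Liu and B. Yang, \emph{Finite-time blowup for focusing nonlinear Schr\"odinger equations with $0<s_c\le1/2$}, arXiv:2612.14554.
\bibitem{McC} R. J. McCann, \emph{A convexity principle for interacting gases}, Adv. Math. 128 (1997).
\bibitem{MVS} V. Moroz and J. Van Schaftingen, \emph{Groundstates of nonlinear Choquard equations: existence, qualitative properties and decay asymptotics}, J. Funct. Anal. 265 (2013).
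\bibitem{Wei} M. I. Weinstein, \emph{Nonlinear Schr\"odinger equations and sharp interpolation estimates}, Comm. Math. Phys. 87 (1983).
\bibitem{XZZ} J. Xia, C. Zhang and X. Zhang, \emph{Positive solutions to the nonlinear Choquard equation: symmetry, uniqueness, and nondegeneracy}, arXiv:2611.05138.
\bibitem{Yang} B. Yang, \emph{Finite-time blowup for the 3D focusing cubic nonlinear Schr\"odinger equation}, arXiv:2611.40675.
\bibitem{Zhou} T. Zhou, \emph{Threshold solutions for the focusing generalized Hartree equations}, arXiv:2204.01567.
\end{thebibliography}
\end{document}
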